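\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rd}{\R^d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\indic}{\mathds 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cTF}{c_{\mathrm{TF}}}
\newcommand{\TTF}{T_{\mathrm{TF}}}
\newcommand{\TW}{T_{\mathrm W}}
\newcommand{\wt}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title[Gradient Correction to the Thomas--Fermi Energy]{Optimal Gradient Correction to the Thomas--Fermi Kinetic Energy and the Kirzhnits Expansion}
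\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The lowest kinetic energy of fermions with a prescribed density $\rho$ is a basic object of density functional theory. Its semiclassical approximation is the Thomas--Fermi energy. We prove that, in every dimension, the two differ by at most a universal multiple of the von Weizs\"acker term $\int|\nabla\sqrt\rho|^2$. Earlier bounds of this type lost a factor $1\pm\eps$ in the Thomas--Fermi constant. Our upper bound is the inequality proposed by March and Young in 1958, for mixed states and up to the constant in front of the gradient. We use it to prove the gradient expansion predicted by Kirzhnits in 1957, with the coefficient $1/9$ in dimension three, for smooth densities satisfying a non-periodicity condition. The proof replaces the Fermi projection by a family of projections that keep its jump in phase space and depend on the potential only locally.
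\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The one-body observables of a system of fermions in $\Rd$ are determined by a trace class operator $\gamma$ on $L^2(\Rd)$ satisfying the Pauli principle $0\le\gamma\le1$. If $\gamma=\sum_l|u_l\rangle\langle u_l|$, its density is $\rho_\gamma=\sum_l|u_l|^2$ and its kinetic energy is $\Tr(-\Delta\gamma)=\sum_l\|\nabla u_l\|_2^2$. The subject of this paper is the convex functional
\begin{equation}\label{eq:def_T}
	T(\rho):=\inf\big\{\Tr(-\Delta\gamma)\ :\ 0\le\gamma\le1,\ \rho_\gamma=\rho\big\},
\end{equation}
defined for $\rho\ge0$ with $\sqrt\rho\in H^1(\Rd)$. It is the kinetic energy used in Kohn--Sham theory with fractional occupation numbers, see \cite{Lieb83,LLS23}.

In the classical picture, $\gamma$ becomes a function on the phase space with values in $[0,1]$, and the best choice is the characteristic function of a set $\{|\xi|^2<U(x)\}$. Let $B$ be the unit ball of $\Rd$ and
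\[
	\kappa:=\frac{|B|}{(2\pi)^d},\qquad \cN(u):=\kappa\,u_+^{d/2},\qquad \cTF:=\frac d{d+2}\,\kappa^{-2/d}.
\]
The Fermi level $U$ is fixed by $\cN(U)=\rho$, and the resulting energy is the first of the two functionals
\[
	\TTF(\rho):=\cTF\int_{\Rd}\rho^{1+2/d},\qquad \TW(\rho):=\int_{\Rd}|\nabla\sqrt\rho|^2 .
\]
We show that the second one controls the error made in this approximation.

\subsection{Gradient corrections}

Von Weizs\"acker \cite{Weizsacker} proposed to approximate $T$ by $\TTF+\TW$. For slowly varying densities, or equivalently for $N\rho$ with $N$ large, Kirzhnits \cite{Kirzhnits} found by a formal computation that the gradient term should be divided by $9$ when $d=3$. In dimension $d$ the prediction is
\begin{equation}\label{eq:Kirzhnits}
	T(N\rho)=N^{1+2/d}\,\TTF(\rho)+\frac{d-2}{3d}\,N\,\TW(\rho)+o(N).
\end{equation}
March and Young \cite{MarchYoung} proposed that, for every density,
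\begin{equation}\label{eq:MY}
	T(\rho)\le\TTF(\rho)+\TW(\rho),
\end{equation}
even with a Slater determinant as a trial state. Their argument is correct only when $d=1$, and Lieb \cite{Lieb83} recorded the higher dimensional case as an open problem. We refer to the review \cite{LLS23} for both questions.

To our knowledge, the best general estimates with a leading constant close to $\cTF$ are
\begin{equation}\label{eq:known}
	(1-\eps)\,\TTF(\rho)-C_\eps\,\TW(\rho)\le T(\rho)\le(1+\eps)\,\TTF(\rho)+C_\eps\,\TW(\rho).
\end{equation}
The lower bound is a variant of the Lieb--Thirring inequality \cite{LT}, due to Nam \cite{Nam} and improved by Seiringer and Solovej \cite{SeiringerSolovej}. The upper bound is due to Lewin, Lieb and Seiringer \cite{LLS20}. In all these works $C_\eps$ grows at least like $1/\eps$. Applied to $N\rho$, they give at best an error $O(N^{1+1/d})$, whereas \eqref{eq:Kirzhnits} predicts $O(N)$. Reaching that order amounts to taking $\eps=0$ in \eqref{eq:known}.

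More is known about the dual problem of summing the negative eigenvalues of $-\hbar^2\Delta-U$ for a fixed potential. Solovej and Spitzer \cite{SolovejSpitzer} obtained a relative error $o(\hbar)$ with modified coherent states. Microlocal methods give $O(\hbar^2)$ for smooth potentials \cite{HelfferRobert}, and for potentials with two or more derivatives \cite{BronsteinIvrii,Mikkelsen}. These results do not give bounds in terms of $\TW$ alone, and they do not produce states with a prescribed density.

\subsection{Motivation: projections and characteristic functions}

Our approach is related to the idea of Lafleche \cite{Lafleche} that a projection should be treated as a characteristic function on the phase space, whose regularity is found by comparing it with its translates. He proved that projections of rank $(2\pi\hbar)^{-d}$ have at most half a derivative in Hilbert--Schmidt norm, uniformly in $\hbar$, and that Fermi projections of smooth potentials have exactly this regularity. See \cite{CardenasLafleche} for less regular potentials.

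There are two obstacles to getting past \eqref{eq:known}. On the one hand, the jump has to be kept. Heuristically, smoothing it over a width $\sigma$ in momentum and $\hbar/\sigma$ in position has a relative cost $\sigma^2+\hbar^2/\sigma^2\ge2\hbar$, which is the error in \eqref{eq:known} for $N=\hbar^{-d}$. On the other hand, a true projection is too rough to be expanded in a Schatten norm. We therefore work with true projections, but compare them with their translates in a weaker, local topology. In each small ball of momenta we modify the dispersion relation outside the ball, so that all waves travel in about the same direction. They never come back, and the Fermi projection then depends smoothly and almost locally on the potential, even if the potential is only bounded. First order variations cancel by translation invariance, and what is left is of the size of $\TW$.

Several tools come from elsewhere. Cutting the Fermi surface into almost flat pieces is customary in bosonization \cite{Luther,BNPSS}. The pieces are glued by the coherent state identity used in \cite{Lieb81TF}. The propagation estimate is a maximal velocity bound of the type proved in \cite{APSS}. Localization along the level sets of $\rho$ is taken from \cite{LLS20,SeiringerSolovej}.

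\section{Main results}

There are two results. Theorem~\ref{thm:bound} holds for every density and identifies the size of the error in the Thomas--Fermi approximation. Theorem~\ref{thm:expansion} computes this error to leading order for slowly varying densities. We ignore spin, since with $q$ spin states the functional is $q\,T(\rho/q)$.

\subsection{Bounds with the exact Thomas--Fermi constant}

\begin{thm}\label{thm:bound}
	For every $d\ge1$ there is a constant $C_d$ such that, for all $\rho\ge0$ with $\sqrt\rho\in H^1(\Rd)$,
	\begin{equation}\label{eq:main}
		\Big|\,T(\rho)-\cTF\int_{\Rd}\rho^{1+2/d}\,\Big|\le C_d\int_{\Rd}|\nabla\sqrt\rho|^2 .
	\end{equation}
\end{thm}

\begin{remark}
	Since $T(\rho)=\TW(\rho)$ when $\int\rho\le1$, letting the mass tend to $0$ shows that $C_d\ge1$. Our proof does not give the constant $1$ of \eqref{eq:MY}, and our trial operators are not projections. Those two refinements are not settled here.
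\end{remark}

The theorem carries over to Coulomb systems. Let $d=3$ and let $\int\rho=N$ be an integer. Denote by $\mathcal F(\rho)$ the infimum of the expectation of $\sum_j-\Delta_{x_j}+\sum_{j<k}|x_j-x_k|^{-1}$ over all mixed states of $N$ fermions with density $\rho$, and set $\mathcal D(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}\dd x\dd y$. The Coulomb energy of any such state is at least $\mathcal D(\rho)-1.68\int\rho^{4/3}$ \cite{LiebOxford}. Every $0\le\gamma\le1$ with trace $N$ is the one-particle operator of a state whose Coulomb energy is at most $\mathcal D(\rho_\gamma)$ \cite{Lieb81VP}. Combining these facts with \eqref{eq:main} gives the following.

\begin{cor}
	With the above notation,
	\[
		-C_3\,\TW(\rho)-1.68\int_{\R^3}\rho^{4/3}\le\mathcal F(\rho)-\TTF(\rho)-\mathcal D(\rho)\le C_3\,\TW(\rho).
	\]
	In particular, the Thomas--Fermi--von Weizs\"acker energy with the exact constant $\cTF$ and the gradient coefficient $C_3$ is an upper bound for the ground state energy of every atom and molecule.
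\end{cor}

\subsection{The case of slowly varying densities}

\begin{thm}\label{thm:expansion}
	Let $d\ge2$ and let $\rho>0$ satisfy $\sqrt\rho\in H^1(\Rd)$. Assume that $U=(\rho/\kappa)^{2/d}$ is smooth and bounded with all its derivatives. Assume also that the periodic points of the Hamiltonian flow of $p(x,\xi)=|\xi|^2-U(x)$ form a null subset of the hypersurface $\Sigma=\{p=0\}$. Then \eqref{eq:Kirzhnits} holds as $N\to\infty$. In particular, for $d=3$,
	\[
		T(N\rho)=N^{5/3}\,\cTF\int_{\R^3}\rho^{5/3}+\frac N9\int_{\R^3}|\nabla\sqrt\rho|^2+o(N).
	\]
\end{thm}

\begin{remark}
	The condition on the flow is the usual one in two-term spectral asymptotics \cite{SafarovVassiliev}, where it excludes shell oscillations. It holds for instance for isotropic Gaussians. In that case the angle swept between a pericenter and the next apocenter is an analytic function of the angular momentum, with limits $\pi/2$ and $\pi/\sqrt2$. It is thus a rational multiple of $\pi$ for only countably many values of the angular momentum.
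\end{remark}

Theorem~\ref{thm:bound} enters the proof of Theorem~\ref{thm:expansion} twice. Its local form controls the tails of $\rho$, where the semiclassical approximation fails. It also lets us correct the density of a trial state at a negligible cost.

\section{The explicit example of dimension one}

This section only illustrates the method. Write $D=-i\nabla$. For $d=1$, let $k=\pi\rho$ be the Fermi momentum and $S$ a primitive of $k$. The first order operators $D\mp k$ are conjugate to $D$, so that their Fermi projections are
\[
	P_\pm:=\indic_{D\mp k<0}=e^{\pm iS}\,\indic_{D<0}\,e^{\mp iS},\qquad (P_+-P_-)(x,y)=\frac{\sin(S(x)-S(y))}{\pi\,(x-y)} .
\]
The kernel depends only on the values of $k$ between $x$ and $y$, and it equals $\rho$ on the diagonal. The projection $\indic_{D^2-k^2<0}$ has no such property, since it feels waves reflected far away. The state of March and Young is a close relative of $P_+-P_-$, namely
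\[
	\gamma(x,y)=\sqrt{\rho(x)\rho(y)}\;\frac{\sin(S(x)-S(y))}{S(x)-S(y)} .
\]
In the variable $S$ this is the restriction of $\indic_{|D|<1}$ to an interval, so $0\le\gamma\le1$. Differentiating the kernel gives $\Tr(-\Delta\gamma)=\TTF(\rho)+\TW(\rho)$. In higher dimension a change of variables distorts the Fermi ball, but the locality of $P_\pm$ survives, as we now show.

\section{One-way projections depend locally on the potential}

We set $\check f(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}f(\xi)\dd\xi$, so that $f(D)$ has the kernel $\check f(x-y)$. Let $\wt y=(1+|y|^2)^{1/2}$, $m=d+2$ and $K=6m+4$. We use the norms
\[
	\|h\|_*=\|\wt y^{-m}h\|_\infty,\qquad \|h\|_{\cH}=\|\wt y^{-m}h\|_2,\qquad \|\phi\|_{(K)}=\|\wt y^K\phi\|_2,
\]
and we call $\cH$ the Hilbert space defined by the second one. All potentials are real.

\subsection{The projections}

Fix a real $r_1\in C_c^\infty(\Rd)$ equal to $|\xi|^2$ on $B$, and let $r(\xi)=\eps^2r_1(\xi/\eps)$ with
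\[
	\eps:=\min\Big(\frac15,\frac1{2C_0}\Big),\qquad C_0:=\int_{\Rd}|\check r_1(x)|\,(1+|x|)^{2K+2}\dd x .
\]
For $\zeta\in\Rd$ and $U\in L^\infty(\Rd)$, consider the self-adjoint operator
\[
	H_\zeta[U]:=2\zeta\cdot D-|\zeta|^2+r(D-\zeta)-U .
\]
It acts like $-\Delta-U$ on functions whose Fourier transform is supported in $\zeta+\eps B$. Define
\[
	P_\zeta[U]:=\begin{cases}1&\text{if }|\zeta|\le1/2,\\ \indic_{H_\zeta[U]<0}&\text{if }1/2<|\zeta|<2,\\ 0&\text{if }|\zeta|\ge2.\end{cases}
\]
Translating $P_\zeta[U]$ in space is the same as translating $U$. The next result therefore compares a projection with its translates.

\begin{prop}\label{prop:local}
	If $\|\phi\|_{(K)}$ and $\|\psi\|_{(K)}$ are finite, the function $\Phi(U)=\langle\phi,P_\zeta[U]\psi\rangle$ is of class $C^3$ on $L^\infty(\Rd)$. For $0\le j\le3$,
	\[
		\big|\mathrm d^j\Phi(U)[h_1,\dots,h_j]\big|\le C\,\|\phi\|_{(K)}\|\psi\|_{(K)}\,\|h_1\|_*\cdots\|h_j\|_*,
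	\]
	with $C$ independent of $U$ and $\zeta$.
\end{prop}

\begin{proof}
	We may assume that $v:=2\zeta$ satisfies $1<|v|<4$. Write $H=H_\zeta[U]$ and
	\[
		\sigma_t(x):=1+\big(|x-tv|-t/2\big)_+ .
	\]

	\step{Step 1: propagation} We claim that for $0\le s\le t$ and all integers $1\le k\le K$,
	\begin{equation}\label{eq:propagation}
		\|\sigma_t^k\,e^{-i(t-s)H}\psi\|_2\le C\,\|\sigma_s^k\,\psi\|_2 .
	\end{equation}
	The function $u_t(x)=(e^{-i(t-s)H}\psi)(x+tv)$ solves
	\[
		i\partial_tu_t=\big(r(D-\zeta)-|\zeta|^2-U(x+tv)\big)u_t .
	\]
	The generator is bounded and strongly continuous in $t$ on every polynomially weighted $L^2$ space, which justifies the computation below. Let $\omega$ be defined by $\omega(-\infty)=1$ and $\omega'(\tau)=(1+\tau_+)^{2k-1}(1+\tau_-)^{-2}$, and let $\tau_t(x)=\eps(|x|-t/2)$. Since $\omega'(\tau)\le(1+|\tau-\tilde\tau|)^{2K+1}\omega'(\tilde\tau)$, the mean value theorem gives
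	\[
		|\omega(\tau_t(x))-\omega(\tau_t(y))|\le(1+\eps|x-y|)^{2K+2}\sqrt{\omega'(\tau_t(x))\,\omega'(\tau_t(y))}.
	\]
	The potential commutes with $\omega(\tau_t)$, and the kernel of $r(D-\zeta)$ has modulus $\eps^{d+2}|\check r_1(\eps(x-y))|$. By Young's inequality,
	\[
		\frac{\mathrm d}{\mathrm dt}\int\omega(\tau_t)|u_t|^2\le\Big(-\frac\eps2+C_0\,\eps^2\Big)\int\omega'(\tau_t)|u_t|^2\le0 .
	\]
	As $\omega(\tau)$ is comparable to $(1+\tau_+)^{2k}$, this proves \eqref{eq:propagation}.

	\step{Step 2: derivatives of the propagator} For $0\le s\le t$, the bounds on $|v|$ imply
	\begin{equation}\label{eq:weights}
		\wt x\le C\,(1+t)\,\sigma_s(x),\qquad 1+t\le C\,\wt x\,\sigma_t(x).
	\end{equation}
	By Duhamel's formula, the $j$-th derivative of $e^{-itH}\psi$ with respect to $U$ is obtained by integrating
	\[
		\psi'=i^j\,e^{-i(t-s_1)H}\,h_1\,e^{-i(s_1-s_2)H}\cdots h_j\,e^{-is_jH}\psi
	\]
	over $t\ge s_1\ge\dots\ge s_j\ge0$ and summing over the orderings of the $h_i$. We use \eqref{eq:propagation} for each propagator. By the first bound in \eqref{eq:weights}, each $h_i$ costs $m$ powers of the weight and a factor $C(1+t)^m\|h_i\|_*$. Hence
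	\[
		\|\sigma_t^{K-jm}\psi'\|_2\le C\,(1+t)^{jm}\,\|\psi\|_{(K)}\prod_i\|h_i\|_* .
	\]
	The second bound in \eqref{eq:weights} gives $\|\sigma_t^{jm-K}\phi\|_2\le C(1+t)^{jm-K}\|\phi\|_{(K)}$. Since $2jm-K\le-4$, we obtain for $0\le j\le3$
	\begin{equation}\label{eq:return}
		\big|\mathrm d^j\langle\phi,e^{-itH}\psi\rangle[h_1,\dots,h_j]\big|\le\frac{C\,|t|^j}{(1+|t|)^4}\,\|\phi\|_{(K)}\|\psi\|_{(K)}\prod_i\|h_i\|_* .
	\end{equation}
	Negative times are included by exchanging $\phi$ and $\psi$.

	\step{Step 3: the projection} The decay in \eqref{eq:return} for $j=0$ shows that $H$ has no eigenvalue. Thus $P_\zeta[U]=\frac12(1-\operatorname{sgn}H)$, and the spectral theorem gives
	\[
		\Phi(U)-\Phi(0)=-\frac1\pi\int_0^\infty\big\langle\phi,\big(\sin(tH_\zeta[U])-\sin(tH_\zeta[0])\big)\psi\big\rangle\frac{\mathrm dt}t .
	\]
	By \eqref{eq:return}, the integral converges absolutely and can be differentiated three times, with continuous derivatives satisfying the stated bounds.
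\end{proof}

\subsection{Gluing the projections}

Fix a real and even $g\in C_c^\infty(\eps B)$ with $\int g^2=1$. Set $g_\zeta=g(D-\zeta)$ and $\eta=(2\pi)^d|\check g|^2$. Then $\eta$ is an even Schwartz probability density, and Plancherel's theorem gives
\begin{equation}\label{eq:coherent}
	\int_{\Rd}g_\zeta^2\dd\zeta=1,\qquad \int_{\Rd}g_\zeta\,(-\Delta-U)\,g_\zeta\dd\zeta=-\Delta-\eta*U
\end{equation}
as quadratic forms. There is no localization error in the kinetic energy. For $\frac12\le U\le2$ we define
\[
	G[U]:=\int_{|\zeta|<2}g_\zeta\,P_\zeta[U]\,g_\zeta\dd\zeta,\qquad M[U]:=\int_{|\zeta|<2}g_\zeta\,P_\zeta[U]\,(\Delta+U)\,g_\zeta\dd\zeta .
\]
Both operators are bounded and act on a bounded set of momenta, so they have smooth kernels.

\begin{prop}\label{prop:gluing}
	If $\frac12\le U\le2$, then
	\[
		0\le G[U]\le1,\qquad M[U]\ge0,\qquad -\Delta-\eta*U\ge-M[U].
	\]
	If $U=u$ is constant, then $G[u]=\indic_{-\Delta<u}$ and $M[u]=(\Delta+u)_+$.
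\end{prop}

\begin{proof}
	The bounds on $G[U]$ follow from \eqref{eq:coherent}. Let $M_\zeta=g_\zeta P_\zeta[U](\Delta+U)g_\zeta$. By \eqref{eq:coherent} again, it suffices to check that $M_\zeta\ge0$ and $g_\zeta(-\Delta-U)g_\zeta\ge-M_\zeta$ for all $\zeta$. For $1/2<|\zeta|<2$ this holds because $(-\Delta-U)g_\zeta=H_\zeta[U]g_\zeta$, so that $M_\zeta=g_\zeta(H_\zeta[U])_-\,g_\zeta$. In the other two cases it holds because, on $\zeta+\eps B$, one has $|\xi|^2<1/2$ if $|\zeta|\le1/2$ and $|\xi|^2>2$ if $|\zeta|\ge2$. The same observations give $P_\zeta[u]g_\zeta=\indic_{-\Delta<u}\,g_\zeta$ for all $\zeta$, which proves the last statement.
\end{proof}

\subsection{Cancellation of first order terms}

Let $I$ be a bounded open interval. Consider a real function $F(c,V)$ of a number $c\in I$ and a function $V\in L^\infty(\Rd)$ with essential range in $I$. We say that $F$ is \emph{quasi-local} if it is bounded, of class $C^3$, and for $1\le j\le3$
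\[
	\big|\mathrm d^jF(c,V)[(a_1,h_1),\dots,(a_j,h_j)]\big|\le C\prod_i\big(|a_i|+\|h_i\|_\cH\big).
\]
Sums, products and smooth functions of quasi-local functionals are quasi-local. We write
\[
	F_V(x):=F\big(V(x),V(x+\cdot)\big).
\]

Our examples arise as follows. Suppose that $\phi$ and $\psi$ are bounded affine functions of $V\in\cH$ for the norm $\|\cdot\|_{(K)}$. Since $\|\eta*h\|_*\le C\|h\|_\cH$, Proposition~\ref{prop:local} shows that
\begin{equation}\label{eq:example}
	\operatorname{Re}\,\big\langle\phi(V),P_\zeta[1+\eta*V]\,\psi(V)\big\rangle\quad\text{is quasi-local, uniformly in }\zeta .
\end{equation}
Note also that $g_\zeta$ is bounded for the norm $\|\cdot\|_{(K)}$, uniformly in $\zeta$.

\begin{prop}\label{prop:average}
	Let $F$ be quasi-local, with $F(c,c)=0$ for all constants $c\in I$ and $\mathrm dF(c_0,c_0)=0$ for some $c_0\in I$. If $V$ has essential range in $I$ and $V-c_0\in H^1(\Rd)$, then $F_V\in L^1(\Rd)$ and
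	\[
		\Big|\int_{\Rd}F_V\Big|\le C_F\,\|\nabla V\|_2^2 .
	\]
\end{prop}

\begin{proof}
	Let $k_c\in\cH$ represent the linear form $\partial_VF(c,c)$, and set $\delta_yV=V(\cdot+y)-V$. Taylor's formula at the constant $c=V(x)$ gives
	\[
		F_V(x)=\int k_{V(x)}(y)\,\delta_yV(x)\,\frac{\mathrm dy}{\wt y^{2m}}+O\Big(\int|\delta_yV(x)|^2\frac{\mathrm dy}{\wt y^{2m}}\Big).
	\]
	As $\|\delta_yV\|_2\le|y|\,\|\nabla V\|_2$, the last term has $L^1$ norm at most $C\|\nabla V\|_2^2$.

	By the bounds on $\mathrm d^2F$ and $\mathrm d^3F$, the map $c\mapsto k_c$ belongs to $H^2(I;\cH)$. By Fubini's theorem and the embedding $H^2(I)\subset C^1(\bar I)$, we may assume that $k_c(y)$ is $C^1$ in $c$, with $\ell(y):=\sup_c|\partial_ck_c(y)|$ in $\cH$. Since $k_{c_0}=0$, we have $|k_{V(x)}(y)|\le\ell(y)|V(x)-c_0|$, so the first term is absolutely integrable in $(x,y)$. Let $J_y(c)=\int_{c_0}^ck_{c'}(y)\dd c'$. Then $J_y(V)\in L^1(\Rd)$ and
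	\[
		\big|k_{V(x)}(y)\,\delta_yV(x)-\big(J_y(V(x+y))-J_y(V(x))\big)\big|\le\tfrac12\,\ell(y)\,|\delta_yV(x)|^2 .
	\]
	The difference of the two values of $J_y$ has integral zero in $x$. The integral of the first term is therefore at most $\frac12\|\nabla V\|_2^2\int\ell(y)|y|^2\wt y^{-2m}\dd y$ in absolute value. This is finite because $2m>d+4$.
\end{proof}

\section{Proof of the bounds with the exact Thomas--Fermi constant}

We first treat a region in which the density stays close to a given level $\lambda$.

\begin{prop}\label{prop:level}
	There is $b>1$, depending only on $d$, with the following property. For every nonnegative $\theta\in C_c^\infty((1/b,b))$ there is a constant $C$ such that, if $\sqrt\rho\in H^1(\Rd)$, $\lambda>0$ and
	\[
		\vartheta:=\theta(\rho/\lambda),\qquad W:=\int_{\{\lambda/b<\rho<b\lambda\}}|\nabla\sqrt\rho|^2,
	\]
	then the following holds.
	\begin{itemize}
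		\item[(i)] Every $0\le\gamma\le1$ with density $\rho$ and finite kinetic energy satisfies
		\[
			\Tr(-\Delta\,\vartheta\gamma\vartheta)\ge\cTF\int\vartheta^2\rho^{1+2/d}-C\,W .
		\]
		\item[(ii)] There is an operator $0\le\gamma'\le\vartheta^2$ with density $\vartheta^2\rho$ such that
		\[
			\Tr(-\Delta\gamma')\le\cTF\int\vartheta^2\rho^{1+2/d}+C\,W .
		\]
	\end{itemize}
\end{prop}

\begin{proof}
	All terms scale in the same way under unitary dilations, so in each part we are free to choose the value of $\lambda$. We use the truncated density
	\[
		n:=\min\big(\max(\rho,\lambda/b),\,b\lambda\big).
	\]
	It satisfies $n-\lambda/b\in H^1(\Rd)$ and $\|\nabla n\|_2^2\le4b\lambda W$. Moreover $\vartheta=\theta(n/\lambda)$, and $n=\rho$ on the set $\{\vartheta\ne0\}$, which has finite measure.

	\step{Step 1: the lower bound} Take $\lambda=\kappa$ and assume $b\le1.1$. Define $V$ by $\cN(1+V)=n$. Its essential range lies in $I=(-\frac12,\frac12)$. Proposition~\ref{prop:gluing} with $U=1+\eta*V$, together with $\gamma\le1$, gives
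	\begin{align*}
		\Tr(-\Delta\,\vartheta\gamma\vartheta)&\ge\int\vartheta^2\,n\;\eta*U-\Tr(\vartheta M[U]\vartheta)\\
		&=\cTF\int\vartheta^2\rho^{1+2/d}+\int F_V ,
	\end{align*}
	where, with $n_c=\cN(1+c)$,
	\[
		F(c,V)=\theta(n_c/\kappa)^2\Big(n_c\big(1+\eta*\eta*V(0)\big)-M[1+\eta*V](0,0)-\cTF\,n_c^{1+2/d}\Big).
	\]
	With $\phi_\zeta(y)=e^{i\zeta\cdot y}\check g(y)$, we have
	\[
		M[U](0,0)=\int_{|\zeta|<2}\langle\phi_\zeta,P_\zeta[U](\Delta+U)\phi_\zeta\rangle\dd\zeta,
	\]
	so $F$ is quasi-local by \eqref{eq:example}. It vanishes on constants because
	\[
		(\Delta+u)_+(0,0)=u\,\cN(u)-\cTF\,\cN(u)^{1+2/d}.
	\]
	It also vanishes identically for $c$ near $c_0=b^{-2/d}-1$, and $V-c_0\in H^1$. Proposition~\ref{prop:average} now proves (i).

	\step{Step 2: a family of trial operators} The density of $G[U]$ is smooth, so a further operation is needed to reproduce the high frequencies of $n$. Fix a radial $\beta\in C_c^\infty(\Rd)$ with $0\le\beta\le1$ and $\{\beta=1\}=\bar B$. Let $\Lambda\ge1$ be a constant to be chosen in Step~3. For $\|V\|_\infty<1/(4\Lambda)$ set
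	\begin{gather*}
		G=G[1+\eta*V],\qquad w=\Lambda\,(V-\eta*V),\qquad X=\beta(D)\,w\,\beta(D),\\
		A=\beta(D)\,(1-X/2),\qquad \Gamma=\sqrt{1+w}\;A\,G\,A^*\sqrt{1+w}.
	\end{gather*}
	Since $\|X\|\le\|w\|_\infty\le1/2$, we have
	\[
		A^*(1+w)A=(1-\tfrac X2)\big(\beta(D)^2+X\big)(1-\tfrac X2)\le1-\tfrac34X^2+\tfrac14X^3\le1,
	\]
	and hence $0\le\Gamma\le1$. The kernel of $AGA^*$ is $\langle\Psi(x),\Psi(y)\rangle$, where
	\[
		\Psi(x):=G^{1/2}\,(1-X/2)\,\check\beta(\cdot-x)\in L^2(\Rd)
	\]
	is a smooth function of $x$, bounded with its derivatives. By translation covariance we can write
	\[
		(1+w)\,\|\Psi\|^2=R_V,\qquad (1+w)\,\|\nabla\Psi\|^2=Q_V ,
	\]
	and $R_V$ is the density of $\Gamma$. Here
	\begin{align*}
		R(c,V)&=\big(1+\Lambda c-\Lambda\,\eta*V(0)\big)\,\langle\psi_0,G\psi_0\rangle,\\
		Q(c,V)&=\big(1+\Lambda c-\Lambda\,\eta*V(0)\big)\sum_{i=1}^d\langle\psi_i,G\psi_i\rangle,
	\end{align*}
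	with $\psi_0=(1-X/2)\check\beta$ and $\psi_i=(1-X/2)\partial_i\check\beta$. For a Schwartz function $\phi$ one has $\|X\phi\|_{(K)}\le C_\phi\Lambda\|V\|_\cH$, so $R$ and $Q$ are quasi-local by \eqref{eq:example}. If $V=c\le0$ is constant, then $w=0$ and $\Gamma=\indic_{-\Delta<1+c}$. Thus
	\begin{equation}\label{eq:constants}
		R(c,c)=\cN(1+c),\qquad Q(c,c)=\cTF\,R(c,c)^{1+2/d}\qquad\text{for }c\le0 .
	\end{equation}

	\step{Step 3: the linearized density} Let $L$ be the derivative of $V\mapsto R_V$ at $V=0$. Bounded linear forms on $\cH$ are given by integrable functions. Hence $L$ is the sum of $\Lambda\kappa$ times the identity and a convolution with an integrable kernel. Its Fourier multiplier is $L_0+\Lambda L_1$, where $L_0$ comes from the variation of $G$ and $\Lambda L_1$ from that of $w$.

	The function $L_0$ is continuous, bounded and independent of $\Lambda$. By \eqref{eq:constants}, $L_0(0)=\cN'(1)>0$. To find $L_1$, we freeze $G=\indic_B(D)$ and use $\beta\indic_B=\indic_B$. The part of $\Gamma$ which is linear in $w$ is then
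	\[
		\tfrac12\,(1-\beta(D)^2)\,w\,\indic_B(D)+\tfrac12\,\indic_B(D)\,w\,(1-\beta(D)^2).
	\]
	Taking its density gives
	\[
		L_1(q)=\Big(1-\int\eta(y)\cos(q\cdot y)\dd y\Big)\int_B\big(1-\beta(\xi+q)^2\big)\frac{\mathrm d\xi}{(2\pi)^d}.
	\]
	This function is continuous, positive for $q\neq0$, and tends to $\kappa$ at infinity. We can therefore fix $\Lambda$ so large that $\inf\operatorname{Re}(L_0+\Lambda L_1)>0$. By Wiener's lemma, $L^{-1}$ is the convolution with a finite real measure. We denote its total variation by $C_L$.

	\step{Step 4: matching the density} Let $\|V\|_\infty,\|V'\|_\infty\le\delta$ and $h=V-V'$. The bound on $\mathrm d^2R$ gives
	\[
		|R_V(x)-R_{V'}(x)-Lh(x)|\le C\delta\,\big(|h(x)|+\|h(x+\cdot)\|_\cH\big).
	\]
	The right side has $L^p$ norm at most $C\delta\|h\|_p$ for $p=2$ and $p=\infty$. We can thus fix $\delta<1/(4\Lambda)$ such that the map $Z_n(V)=V-L^{-1}(R_V-n)$ satisfies
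	\begin{equation}\label{eq:contraction}
		\|Z_n(V)-Z_{n'}(V')\|_p\le\tfrac12\|V-V'\|_p+C_L\|n-n'\|_p,\qquad p\in\{2,\infty\}.
	\end{equation}
	Now take $c_1=-\delta/2$ and $\lambda=\cN(1+c_1)$, and fix $b\in(1,1.1]$ with $C_L(b-1)\lambda\le\delta/8$. By \eqref{eq:constants}, $\|Z_n(c_1)-c_1\|_\infty\le\delta/8$. Hence $Z_n$ is a contraction of the ball $\|V-c_1\|_\infty\le\delta/4$. Its unique fixed point $V$ satisfies $R_V=n$.

	The same holds for any $n'$ with values in $[\lambda/b,b\lambda]$. Applying \eqref{eq:contraction} with $p=2$ to the iterates starting from $c_1$, and then Fatou's lemma, we see that the fixed points satisfy
	\[
		\|V-V'\|_2\le2C_L\|n-n'\|_2 .
	\]
	If $n'$ is a translate of $n$, then by uniqueness $V'$ is the same translate of $V$. This gives $\|\nabla V\|_2\le C\|\nabla n\|_2$. If $n'=\lambda/b$, then $V'$ is translation invariant, so it is a constant $c_0$ with $R(c_0,c_0)=\lambda/b$. This gives $V-c_0\in L^2$.

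	\step{Step 5: the upper bound} Let $\gamma'=\vartheta\Gamma\vartheta$ for this $V$. Then $0\le\gamma'\le\vartheta^2$, and its density is $\vartheta^2n=\vartheta^2\rho$. With $f=\vartheta\sqrt{1+w}$ and $s=\|\Psi\|^2=n/(1+w)$,
	\[
		\Tr(-\Delta\gamma')=\int\|\nabla(f\Psi)\|^2=\int\big(s\,|\nabla f|^2+f\,\nabla f\cdot\nabla s\big)+\int\vartheta^2Q_V .
	\]
	The functions $f$ and $s$ are bounded, and by Step~4 their gradients have $L^2$ norm at most $C\|\nabla n\|_2$. The first integral is thus at most $CW$. The second one equals $\cTF\int\vartheta^2\rho^{1+2/d}+\int F_V$, where now
	\[
		F=\theta(R/\lambda)^2\,\big(Q-\cTF R^{1+2/d}\big).
	\]
	On $I=(-\delta,0)$ this functional is quasi-local. It vanishes on constants by \eqref{eq:constants}, and it vanishes near $(c_0,c_0)$. Proposition~\ref{prop:average} proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
	Fix a nonnegative $\theta\in C_c^\infty((1/b,b))$ such that $\sum_{j\in\Z}\theta(b^{-j}t)^2=1$ for all $t>0$. We apply Proposition~\ref{prop:level} at the levels $\lambda=b^j$, and call $\vartheta_j$, $W_j$ and $\gamma'_j$ the corresponding objects. Note that $\sum_jW_j\le2\,\TW(\rho)$.

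	The operator $\sum_j\gamma_j'$ lies between $0$ and $1$ and has density $\rho$. Summing (ii) gives the upper bound in \eqref{eq:main}.

	For the lower bound, let $\gamma=\sum_l|u_l\rangle\langle u_l|$ be admissible in \eqref{eq:def_T}, with finite kinetic energy. By the chain rule, $\sum_j\vartheta_j\nabla\vartheta_j=0$ and $\rho\sum_j|\nabla\vartheta_j|^2\le C|\nabla\sqrt\rho|^2$ almost everywhere. As $|u_l|^2\le\rho$, we have $\vartheta_ju_l\in H^1$, and expanding the squares gives
	\begin{equation}\label{eq:IMS}
		\sum_j\Tr(-\Delta\,\vartheta_j\gamma\vartheta_j)\le\Tr(-\Delta\gamma)+\sum_j\int\rho\,|\nabla\vartheta_j|^2 .
	\end{equation}
	The last term is at most $C\,\TW(\rho)$, and summing (i) ends the proof.
\end{proof}

\section{Proof of the gradient expansion}

In this section $\rho$ and $U$ are as in Theorem~\ref{thm:expansion}, $N=\hbar^{-d}$ and $H=-\hbar^2\Delta-U$. Since $U$ is Lipschitz and $U^{d/2}$ is integrable, $U$ tends to $0$ at infinity. The negative spectrum of $H$ is thus discrete, and we set $P=\indic_{H<0}$.

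We need a pointwise Weyl law. It is proved by the classical Tauberian argument, as in \cite{SafarovVassiliev,SoggeZelditch} for the Laplace--Beltrami operator. We give the details because we need the Riesz mean as well. We take from \cite[Chapters 8, 10 and 11]{DimassiSjostrand} and \cite{Zworski} the functional calculus, the short time parametrix and the propagation of wave front sets along the Hamiltonian flow.

\begin{prop}\label{prop:Weyl}
	Let $\Omega\subset\Rd$ be compact. Then for $x\in\Omega$,
	\begin{align*}
		\hbar^dP(x,x)&=\rho+\hbar\,e_0,\\
		\hbar^dH_-(x,x)&=U\rho-\cTF\,\rho^{1+2/d}+\hbar^2\Big(\frac{\Delta\rho}6-\frac{d-2}{3d}\,|\nabla\sqrt\rho|^2+e_1\Big),
	\end{align*}
	where $e_0$ and $e_1$ are bounded on $\Omega$ uniformly in $\hbar$ and tend to $0$ almost everywhere as $\hbar\to0$.
\end{prop}

\begin{proof}
	\step{Step 1: loops are negligible} Let $(x_t,\xi_t)$ be the trajectory starting at $z=(x,\xi)\in\Sigma$. We say that $z$ \emph{loops} if $x_t=x$ for some $t\ne0$. We claim that almost every looping point is periodic.

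	Suppose that $z_1$ loops at time $t_1$, and let $\xi'=\xi_{t_1}(z_1)\neq0$. Since $\dot x_t=2\xi_t$, the equation $(x_t-x)\cdot\xi'=0$ defines a smooth function $t=t(z)$ near $(t_1,z_1)$. Every loop in this neighborhood occurs at time $t(z)$, and countably many such neighborhoods cover all loops. The map $z\mapsto(x^*,\xi^*):=(x_{t(z)},\xi_{t(z)})$ preserves the restriction of $\mathrm d\xi\wedge\mathrm dx$ to $\Sigma$. At almost every $z$ where $x^*=x$, one also has $\mathrm dx^*=\mathrm dx$, and therefore
	\[
		\mathrm d(\xi^*-\xi)\wedge\mathrm dx=0\quad\text{on }T_z\Sigma .
	\]
	As $\mathrm dx$ maps $T_z\Sigma$ onto $\Rd$, this gives $\mathrm d\xi^*(0,Y)=Y$ for every $Y\perp\xi$. Differentiating $|\xi^*|^2=U(x^*)$ in the direction $(0,Y)$ then yields $\xi^*\cdot Y=0$, so $\xi^*=\pm\xi$. By time reversal, $\xi^*=-\xi$ would imply $\xi_{t(z)/2}=0$, which is impossible on $\Sigma$. This proves the claim.

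	By Fubini's theorem, almost every $x$ is \emph{non-focal}, meaning that the looping momenta form a null subset of the sphere $\Sigma_x=\{|\xi|^2=U(x)\}$.

	\step{Step 2: smooth functions of $H$} For $f\in C_c^\infty(\R)$, the Weyl symbol of $f(H)$ is
	\[
		f(p)+\hbar^2\Big(\tfrac14\,\Delta U\,f''(p)+\tfrac1{12}\big(2\,\xi\cdot\nabla^2U\,\xi-|\nabla U|^2\big)f'''(p)\Big)+O\big(\hbar^3\wt\xi^{-\infty}\big).
	\]
	We integrate in $\xi$ and use $\int\xi_i\xi_jf'''(p)\dd\xi=-\frac12\delta_{ij}\int f''(p)\dd\xi$. This gives the Wigner--Kirkwood formula $\hbar^df(H)(x,x)=\mathcal S_x(f)+O(\hbar^3)$, where
	\[
		\mathcal S_x(f):=I_f(U)+\hbar^2\Big(\tfrac16\,\Delta U\,I_f''(U)+\tfrac1{12}\,|\nabla U|^2\,I_f'''(U)\Big)
	\]
	and $I_f(u):=\int f(E)\,\cN'(u+E)\dd E$.

	Let $f_0=\indic_{(-\infty,0)}$ and $f_1(E)=E_-$. Then $I_{f_0}=I'_{f_1}=\cN$. From $\rho=\cN(U)$ we get
	\[
		\Delta\rho=\cN'(U)\Delta U+\cN''(U)|\nabla U|^2,\qquad \cN''(U)|\nabla U|^2=\frac{4(d-2)}d\,|\nabla\sqrt\rho|^2 .
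	\]
	Hence $\mathcal S_x(f_0)=\rho+O(\hbar^2)$, and $\mathcal S_x(f_1)$ is the second expression in the statement with $e_1=0$. Choose $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$, equal to $1$ near $0$ and supported in $|E|<\frac12\min_\Omega U$. The Wigner--Kirkwood formula applies to $(1-\chi)f_l$, because $H$ is bounded below. It remains to treat $\chi f_l$.

	\step{Step 3: short times} Let $\beta$ be either $1$ or a real function in $C_c^\infty(\Rd)$. For $x\in\Omega$, define a positive measure $\nu_\beta$ by
	\[
		\int f\dd\nu_\beta=\hbar^d\big(\beta(\hbar D)\,(f\chi)(H)\,\beta(\hbar D)\big)(x,x).
	\]
	For $|t|\le t_0$, with $t_0>0$ independent of $\beta$, the parametrix gives
	\[
		\int e^{-itE/\hbar}\dd\nu_\beta(E)=\int e^{i(S(t,x,\xi)-x\cdot\xi)/\hbar}\,a(t,x,\xi;\hbar)\,\frac{\mathrm d\xi}{(2\pi)^d}+O(\hbar^\infty).
	\]
	Here $\partial_tS+p(x,\nabla_xS)=0$ and $S|_{t=0}=x\cdot\xi$. The amplitude $a$ has an expansion in powers of $\hbar$, is compactly supported in $\xi\ne0$, and has leading term $\beta^2\chi(p)$ at $t=0$. The phase equals $-t\tilde p$, where $\tilde p$ is smooth and $\tilde p|_{t=0}=p$. For $t_0$ small we can use $\tilde p$ as the radial variable.

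	Let $\varphi$ be an even Schwartz function with integral $1$ and $\supp\hat\varphi\subset(-t_0,t_0)$, and set $\varphi_\hbar=\hbar^{-1}\varphi(\cdot/\hbar)$. Stationary phase in $(t,\tilde p)$ yields, uniformly in $x\in\Omega$,
	\begin{equation}\label{eq:short}
		\varphi_\hbar*\nu_\beta(E)=w_0(E)+\hbar\,w_1(E)+\hbar^2w_2(E)+O\big(\hbar^3\wt E^{-3}\big).
	\end{equation}
	The $w_j$ are smooth and compactly supported, and $w_0(E)$ is $\chi(E)\,\cN'(U+E)$ times the average of $\beta^2$ on the sphere $|\xi|^2=U+E$. Let $\tilde\nu_\beta(J)=\hbar^{-1}\nu_\beta(\hbar J)$ for $J\subset\R$. Taking $\varphi\ge0$ positive on $[-1,1]$, we get
	\begin{equation}\label{eq:window}
		\tilde\nu_\beta([\tau,\tau+1])\le C\,w_0(\hbar\tau)+C_\beta\,\hbar\qquad\text{for all }\tau\in\R .
	\end{equation}

	Next take $\beta=1$ and $\hat\varphi=1$ near $0$. For $f\in C_c^\infty$ we have $\varphi_\hbar*f=f+O(\hbar^\infty)$, so comparing \eqref{eq:short} with Step~2 gives $\int f\,(w_0+\hbar w_1+\hbar^2w_2)=\mathcal S_x(\chi f)$. Both sides are integrals of $f$ against smooth compactly supported functions, so this identity extends to $f_0$ and $f_1$. Consequently, for $l=0,1$,
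	\begin{equation}\label{eq:Tauber}
		\hbar^d(\chi f_l)(H)(x,x)=\mathcal S_x(\chi f_l)+\hbar^{l+1}\int(f_l-\varphi*f_l)\dd\tilde\nu_1+O(\hbar^3).
	\end{equation}
	The function $f_l-\varphi*f_l$ is bounded, rapidly decreasing and continuous away from $0$. Its integral is zero, since its Fourier transform vanishes near $0$. By \eqref{eq:window}, the integral in \eqref{eq:Tauber} is bounded uniformly in $x$ and $\hbar$. It tends to $0$ provided that every vague limit point of $\tilde\nu_1$ is a multiple of Lebesgue measure.

	\step{Step 4: long times} We prove this last property for non-focal $x$. By \eqref{eq:window}, a limit point has uniformly bounded mass on unit intervals. It thus suffices to show that its Fourier transform is supported at $0$, that is,
	\begin{equation}\label{eq:long}
		\int\psi\dd\tilde\nu_1=\hbar^{d-1}\big\langle\delta_x,\psi(H/\hbar)\chi(H)\,\delta_x\big\rangle\to0\qquad\text{if }\hat\psi\in C_c^\infty(\R\setminus\{0\}).
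	\end{equation}
	The momenta in $\Sigma_x$ that loop at a time in $\pm\supp\hat\psi$ form a compact null set. Choose $\beta\in C_c^\infty$ equal to $1$ near this set, and split the second Dirac mass as $\beta(\hbar D)\delta_x+(1-\beta(\hbar D))\delta_x$.

	Consider the part with $1-\beta$. Since $\psi$ decreases rapidly, we may shrink the support of $\chi$ at a cost $O(\hbar^\infty)$. If this support is small enough, no trajectory issued from the wave front set of $\chi(H)(1-\beta(\hbar D))\delta_x$ passes over $x$ at a time in $\pm\supp\hat\psi$. This part is therefore $O(\hbar^\infty)$.

	By the Cauchy--Schwarz inequality, the part with $\beta$ is at most
	\[
		\Big(\int|\psi|\dd\tilde\nu_1\Big)^{1/2}\Big(\int|\psi|\dd\tilde\nu_\beta\Big)^{1/2}.
	\]
	By \eqref{eq:window}, its upper limit is at most $C_\psi\|\beta\|_{L^2(\Sigma_x)}$, which can be made arbitrarily small. This proves \eqref{eq:long}.
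\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
	Let $T_\hbar(\rho)=\hbar^{d+2}\,T(\hbar^{-d}\rho)$ and $\mathcal K=\frac{d-2}{3d}\,\TW(\rho)$. We have to show that $T_\hbar(\rho)=\TTF(\rho)+\hbar^2\mathcal K+o(\hbar^2)$.

	Fix $\alpha>0$ and set $W_\alpha=\int_{\{\rho<\alpha\}}|\nabla\sqrt\rho|^2$, which tends to $0$ with $\alpha$. With $\theta$ as in the proof of Theorem~\ref{thm:bound}, let
	\[
		\vartheta_j=\theta\big(\rho/(\alpha b^j)\big),\qquad \Theta=\Big(\sum_{j\ge0}\vartheta_j^2\Big)^{1/2}.
	\]
	Then $\Theta=\theta(\rho/\alpha)$ where $\rho\le\alpha$, and $\Theta=1$ elsewhere. Since $\theta=1$ near $1$, we have $\Theta\in C_c^\infty(\Rd)$. Below, $C$ does not depend on $\alpha$ or $\hbar$. We have $\int\rho\,|\nabla\Theta|^2\le CW_\alpha$, and an integration by parts gives $|\int\Theta^2\Delta\rho|\le CW_\alpha$. By Proposition~\ref{prop:Weyl} and dominated convergence,
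	\begin{equation}\label{eq:bulk}
		\int\Theta^2U\rho-\hbar^d\Tr(\Theta H_-\Theta)=\cTF\int\Theta^2\rho^{1+2/d}+\hbar^2\big(\mathcal K+O(W_\alpha)+o(1)\big).
	\end{equation}

	\step{Step 1: lower bound} Let $0\le\gamma\le1$ have density $\hbar^{-d}\rho$. We use \eqref{eq:IMS} for the partition formed by $\Theta$ and the $\vartheta_j$ with $j<0$. Its error term is at most $C\hbar^{-d}W_\alpha$. Since $H\ge-H_-$, the quantity $\hbar^{d+2}\Tr(-\Delta\,\Theta\gamma\Theta)$ is at least the left side of \eqref{eq:bulk}. For $j<0$ we apply Proposition~\ref{prop:level}\,(i) at the level $\hbar^{-d}\alpha b^j$. Summing gives
	\[
		T_\hbar(\rho)\ge\TTF(\rho)+\hbar^2\big(\mathcal K-CW_\alpha+o(1)\big).
	\]

	\step{Step 2: a trial state with almost the right density} Let $\gamma=\Theta P\Theta+\sum_{j<0}\gamma_j'$, where the $\gamma'_j$ are given by Proposition~\ref{prop:level}\,(ii) at the same levels. Then $0\le\gamma\le1$ and
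	\[
		\hbar^d\rho_\gamma=\rho+e,\qquad e:=\hbar\,\Theta^2e_0 .
	\]
	Summing the identity $\Theta H\Theta=\frac12(\Theta^2H+H\Theta^2)+\hbar^2|\nabla\Theta|^2$ over the negative eigenstates of $H$ gives
	\[
		\Tr(H\,\Theta P\Theta)=-\Tr(\Theta H_-\Theta)+\hbar^2\int|\nabla\Theta|^2P(x,x)\dd x .
	\]
	Together with \eqref{eq:bulk}, this yields
	\begin{equation}\label{eq:trial}
		T_\hbar(\rho+e)\le\TTF(\rho)+\int Ue+\hbar^2\big(\mathcal K+CW_\alpha+o(1)\big).
	\end{equation}
	By Proposition~\ref{prop:Weyl}, $\|e\|_\infty=O(\hbar)$ and $\|e\|_2=o(\hbar)$. Moreover $\Theta P=\Theta f(H)P$ for a fixed $f\in C_c^\infty(\R)$, and the symbol of $\Theta f(H)$ is compactly supported up to $O(\hbar^\infty)$ in the Schwartz space. Up to $O(\hbar^\infty)$ in $H^1$, the density of $\Theta P\Theta$ thus contains only frequencies of size at most $C/\hbar$. The same is true of $\Theta^2\rho$, and hence of $e$. It follows that
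	\[
		\|\nabla e\|_2\le C\hbar^{-1}\|e\|_2+O(\hbar^\infty)\to0 .
	\]

	\step{Step 3: correcting the density} Fix $s\in(0,1)$ and write
	\[
		\rho=(1-s)(\rho+e)+s\,\rho',\qquad \rho':=\rho-\frac{1-s}s\,e .
	\]
	The function $e$ is supported in a fixed compact set, on which $\rho$ is bounded below. Hence $\rho'>0$ for small $\hbar$, and $\TW(\rho')\to\TW(\rho)$. The derivative of $\cTF\,\rho^{1+2/d}$ with respect to $\rho$ is $U$, and $\|e\|_2^2=o(\hbar^2)$. Theorem~\ref{thm:bound} therefore gives
	\[
		T_\hbar(\rho')\le\TTF(\rho)-\frac{1-s}s\int Ue+\hbar^2\big(C_d\,\TW(\rho)+o(1)\big).
	\]
	We combine this with \eqref{eq:trial} by the convexity of $T_\hbar$. The terms $\int Ue$ cancel, and
	\[
		T_\hbar(\rho)\le\TTF(\rho)+\hbar^2\big((1-s)\,\mathcal K+CW_\alpha+s\,C_d\,\TW(\rho)+o(1)\big).
	\]
	Letting $\hbar\to0$, and then $s\to0$ and $\alpha\to0$, in this bound and in Step~1 proves the theorem.
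\end{proof}

\begin{thebibliography}{99}

\bibitem{APSS} J.~Arbunich, F.~Pusateri, I.~M. Sigal, and A.~Soffer. Maximal speed of quantum propagation. \emph{Lett. Math. Phys.}, 111:62, 2021.

\bibitem{BNPSS} N.~Benedikter, P.~T. Nam, M.~Porta, B.~Schlein, and R.~Seiringer. Optimal upper bound for the correlation energy of a Fermi gas in the mean-field regime. \emph{Comm. Math. Phys.}, 374:2097--2150, 2020.

\bibitem{BronsteinIvrii} M.~Bronstein and V.~Ivrii. Sharp spectral asymptotics for operators with irregular coefficients. I. Pushing the limits. \emph{Comm. Partial Differential Equations}, 28:83--102, 2003.

\bibitem{CardenasLafleche} E.~C\'ardenas and L.~Lafleche. Commutator estimates and quantitative local Weyl's law for Schr\"odinger operators with non-smooth potentials. arXiv:2501.01381, 2025.

\bibitem{DimassiSjostrand} M.~Dimassi and J.~Sj\"ostrand. \emph{Spectral Asymptotics in the Semi-Classical Limit}. Cambridge University Press, 1999.

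\bibitem{HelfferRobert} B.~Helffer and D.~Robert. Riesz means of bound states and semiclassical limit connected with a Lieb--Thirring's conjecture. \emph{Asymptotic Anal.}, 3:91--103, 1990.

\bibitem{Kirzhnits} D.~A. Kirzhnits. Quantum corrections to the Thomas--Fermi equation. \emph{Soviet Phys. JETP}, 5:64--71, 1957.

\bibitem{Lafleche} L.~Lafleche. Optimal semiclassical regularity of projection operators and strong Weyl law. arXiv:2302.04816, 2023.

\bibitem{LLS20} M.~Lewin, E.~H. Lieb, and R.~Seiringer. The local density approximation in density functional theory. \emph{Pure Appl. Anal.}, 2:35--73, 2020.

\bibitem{LLS23} M.~Lewin, E.~H. Lieb, and R.~Seiringer. Universal functionals in density functional theory. In E.~Canc\`es and G.~Friesecke, editors, \emph{Density Functional Theory}. Springer, 2023.

\bibitem{Lieb81TF} E.~H. Lieb. Thomas--Fermi and related theories of atoms and molecules. \emph{Rev. Mod. Phys.}, 53:603--641, 1981.

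\bibitem{Lieb81VP} E.~H. Lieb. Variational principle for many-fermion systems. \emph{Phys. Rev. Lett.}, 46:457--459, 1981.

\bibitem{Lieb83} E.~H. Lieb. Density functionals for Coulomb systems. \emph{Int. J. Quantum Chem.}, 24:243--277, 1983.

\bibitem{LiebOxford} E.~H. Lieb and S.~Oxford. Improved lower bound on the indirect Coulomb energy. \emph{Int. J. Quantum Chem.}, 19:427--439, 1981.

\bibitem{LT} E.~H. Lieb and W.~E. Thirring. Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities. In \emph{Studies in Mathematical Physics}, pages 269--303. Princeton University Press, 1976.

\bibitem{Luther} A.~Luther. Tomonaga fermions and the Dirac equation in three dimensions. \emph{Phys. Rev. B}, 19:320--330, 1979.

\bibitem{MarchYoung} N.~H. March and W.~H. Young. Variational methods based on the density matrix. \emph{Proc. Phys. Soc.}, 72:182--192, 1958.

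\bibitem{Mikkelsen} S.~Mikkelsen. Sharp semiclassical spectral asymptotics for Schr\"odinger operators with non-smooth potentials. arXiv:2309.12015, 2023.

\bibitem{Nam} P.~T. Nam. Lieb--Thirring inequality with semiclassical constant and gradient error term. \emph{J. Funct. Anal.}, 274:1739--1746, 2018.

\bibitem{SafarovVassiliev} Yu.~Safarov and D.~Vassiliev. \emph{The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}. American Mathematical Society, 1997.

\bibitem{SeiringerSolovej} R.~Seiringer and J.~P. Solovej. A simple approach to Lieb--Thirring type inequalities. \emph{J. Funct. Anal.}, 285:110129, 2023.

\bibitem{SoggeZelditch} C.~D. Sogge and S.~Zelditch. Riemannian manifolds with maximal eigenfunction growth. \emph{Duke Math. J.}, 114:387--437, 2002.

\bibitem{SolovejSpitzer} J.~P. Solovej and W.~L. Spitzer. A new coherent states approach to semiclassics which gives Scott's correction. \emph{Comm. Math. Phys.}, 241:383--420, 2003.

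\bibitem{Weizsacker} C.~F. von Weizs\"acker. Zur Theorie der Kernmassen. \emph{Z. Phys.}, 96:431--458, 1935.

\bibitem{Zworski} M.~Zworski. \emph{Semiclassical Analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
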